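\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HD}{H_{\mathrm D}}
\newcommand{\Gin}{\Gamma^{\mathrm{in}}}
\newcommand{\Gout}{\Gamma^{\mathrm{out}}}
\newcommand{\av}[1]{[\![#1]\!]}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Pair creation with back-reaction]{Derivation of Schwinger's pair creation rate\\ with back-reaction\\ in two-dimensional quantum electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
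A strong electric field creates particle--antiparticle pairs, whose current in turn depletes the field. We derive this process from the massive Schwinger model without ultraviolet cutoff. In the limit of small charge, and until it is completely screened, the field is classical and obeys the Vlasov--Maxwell equations with Schwinger's pair creation rate as a source.
\end{abstract}

\maketitle

\section{Introduction and Main result}

\subsection{Setting of the problem}

The subject of this paper is the decay of a strong electric field by pair creation. The effect goes back to Sauter \cite{Sa} in 1931 and was computed by Schwinger \cite{Sc} in 1951. In one space dimension, a constant field which exerts the force $v>0$ on fermions of mass $m>0$ creates
\begin{equation}\label{eq:rate}
S(v):=\frac{v}{2\pi}\,e^{-\pi m^2/|v|}
\end{equation}
pairs per unit length and time \cite{Ni}. In this computation the field is prescribed, and the particles interact neither with each other nor back on the field. Since the 1980s the back-reaction has been modelled by inserting a pair creation rate, evaluated at the local field, into the Vlasov--Maxwell equations \cite{KaMa,KESCM}. This model is phenomenological. Our aim is to deduce it from the Schr\"odinger equation of the interacting quantum field theory.

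The theory in question is the massive Schwinger model, that is, quantum electrodynamics in $1+1$ dimensions. On $L^2(\R;\C^2)$, with position $y$ and momentum $p=-i\partial_y$, let
$$
h=p\sigma_3+m\sigma_1\,,\qquad \omega=\sqrt{p^2+m^2}\,,\qquad P_\pm=\tfrac12(1\pm h/\omega)\,.
$$
The Dirac field $\psi(f)$ satisfies the canonical anticommutation relations and acts in the Fock space whose vacuum $\Omega$ is annihilated by all $\psi(P_+f)$ and $\psi^*(P_-f)$. We write $\HD\geq0$ for the free energy operator and $\mathcal N$ for the number of particles plus antiparticles. For a one-particle operator $B$ we denote by $Q(B)$ the normal ordered form of $\psi^*B\psi$.

Fix an even, real function $\phi\in C_c^\infty(-1,1)$ with $\int\phi^2=1$, and put
$$
\theta(y):=\int_0^y\phi^2\,,\qquad \theta^\kappa_x(y):=\theta(\kappa(x-y))\,.
$$
Let $\epsilon>0$ be the charge. By Gauss's law the electric field at $x$, smeared over the length $\kappa^{-1}$, is $\epsilon^{-1}E_\kappa(x)$, where
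\begin{equation}\label{eq:field}
E_\kappa(x):=v_0(\epsilon x)+\epsilon^2Q(\theta_x^\kappa)\,.
\end{equation}
The real function $v_0\in C^\infty(\R)$ describes the field of static external charges. In the axial gauge \cite{Co} the Hamiltonian is
\begin{equation}\label{eq:ham}
H_\kappa:=\HD+\frac1{2\epsilon^2}\int_\R g(\epsilon x)\,E_\kappa(x)^2\,dx\,,\qquad \kappa\geq1\,,
\end{equation}
with a volume cutoff $0\leq g\in C_c^\infty(\R)$. We show in Proposition \ref{prop:ham} that $\tilde H_\kappa:=H_\kappa-\langle\Omega,H_\kappa\Omega\rangle$ converges in the norm resolvent sense as $\kappa\to\infty$. The limit $\tilde H_\infty$ is the Hamiltonian without ultraviolet cutoff. We start from the state without particles and study
$$
\Psi_t:=e^{-it\tilde H_\kappa}\Omega\,,\qquad \kappa\in[1,\infty]\,,
$$
as $\epsilon\to0$. The force $v_0$ stays fixed in this limit, so the field is strong and is not a perturbation.

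A charge density of order $\epsilon^{-1}$ over a length $\epsilon^{-1}$ is needed to change \eqref{eq:field} by order one, and it takes a time $\epsilon^{-1}$ to produce it. During this time the particles reach momenta $q$ of order $\epsilon^{-1}$. We therefore use throughout the variables
$$
\tau=\epsilon t\,,\qquad X=\epsilon x\,,\qquad k=\epsilon q\,.
$$
For a positive field the effective equations are
\begin{align}
\left(\partial_\tau\pm\partial_X+v\,\partial_k\right)f_\pm&=2\pi S(v)\,\delta_0(k)\,,\label{eq:vlasov}\\
\partial_\tau v&=-\frac1{2\pi}\int_\R(f_++f_-)\,dk\,,\label{eq:ampere}
\end{align}
with $f_\pm=0$ and $v=v_0$ at $\tau=0$. Here $f_+$ is the occupation number of particles with momentum $k/\epsilon$, and $f_-$ that of antiparticles with momentum $-k/\epsilon$. We solve this system in Subsection \ref{sec:equiv} by reducing it to a semilinear wave equation for $v$.

\subsection{Main result}

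Our result is local. It holds in any backward light cone in which the field has not yet been screened.

\begin{assumption}\label{ass}
Let $0<T<R$. The function $g$ equals one in a neighborhood of $[-R,R]$, and $v>0$ on
$$
\Delta:=\{(\tau,X):\ 0\leq\tau\leq T,\ |X|\leq R-\tau\}\,.
$$
\end{assumption}

We observe the system on the intermediate length scale $\ell:=\epsilon^{-1/2}$, and we set
$$
\bar E(x):=E_{1/\ell}(x)\,,\qquad \zeta(\tau,X):=(R-\tau-|X|)_+\,.
$$
The first theorem says that the field operator $\bar E$ is concentrated at the classical value $v$.

\begin{theorem}\label{thm:field}
Under Assumption \ref{ass} there are $C,\epsilon_0>0$ such that for all $\epsilon\leq\epsilon_0$, $\kappa\in[1,\infty]$ and $\tau\in[0,T]$,
$$
\int_\R\zeta(\tau,X)\left\langle\Psi_{\tau/\epsilon},\left|\bar E(X/\epsilon)-v(\tau,X)\right|\Psi_{\tau/\epsilon}\right\rangle dX\leq C\epsilon^{1/4}|\log\epsilon|^{1/2}\,.
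$$
\end{theorem}

The second theorem describes the created particles. Let
$$
\phi_x(y):=\ell^{-1/2}\phi((y-x)/\ell)\,,\qquad \phi_{x,q}(y):=e^{iqy}\phi_x(y)\,,
$$
and let $e_\pm(q)\in\C^2$ be unit vectors in the range of $P_\pm(q)$. The occupation numbers of a particle and of a hole at the phase space point $(x,q)$ are the projections
\begin{align*}
\nu_+(x,q)&:=\psi^*(\phi_{x,q}e_+(q))\,\psi(\phi_{x,q}e_+(q))\,,\\
\nu_-(x,q)&:=\psi(\phi_{x,q}e_-(q))\,\psi^*(\phi_{x,q}e_-(q))\,.
\end{align*}

\begin{theorem}\label{thm:pairs}
Let Assumption \ref{ass} hold and let $F_T\in C_c^\infty((T-R,R-T)\times\R)$. Then there are $C,\epsilon_0>0$ such that for all $\epsilon\leq\epsilon_0$ and $\kappa\in[1,\infty]$,
\begin{multline*}
\left|\iint F_T(X,k)\left(\left\langle\Psi_{T/\epsilon},\nu_\pm(X/\epsilon,k/\epsilon)\Psi_{T/\epsilon}\right\rangle-f_\pm(T,X,k)\right)dX\,dk\right|\\
\leq C\epsilon^{1/4}|\log\epsilon|^{1/2}\,.
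\end{multline*}
\end{theorem}

There is a single species of fermions, and neither $v_0/m^2$ nor $T$ has to be small. Suppose, for instance, that $v_0$ is a positive constant. Then $v''=-2S(v)$, and $v$ decreases to zero at the finite time
$$
T_*=\frac12\int_0^{v_0}\Big(\int_v^{v_0}S(v')\,dv'\Big)^{-1/2}dv\,.
$$
If $R\geq T_*$, the theorems apply to every $T<T_*$ and thus cover the whole discharge of the field.

We make no claim about later times. Once the field has changed sign, particles are driven back to momentum zero. One then has to account for Pauli blocking and for interference between successive passages, and this remains open. We also do not expect the exponent $1/4$ to be optimal.

\subsection{Comparison with earlier results}

For $m=0$ the model is exactly solvable and the field obeys a linear Klein--Gordon equation; see \cite{Co}. For $m>0$ the back-reaction has been treated in the mean-field approximation \cite{KESCM}, which is formally the leading term of an expansion in the inverse number of flavors \cite{CHKMPA}. The further step to a Markovian kinetic equation is discussed in \cite{KME}. There are simulations with classical gauge fields \cite{HBG} and with tensor networks \cite{Bu}, and the validity of the mean-field approximation has been tested by linear response \cite{Pl}. The relation between \eqref{eq:rate} and the axial anomaly, which we use below, is explained in \cite{AGP}. These works do not bound the error of the effective description.

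On the rigorous side, pair creation has been proved for prescribed external fields \cite{PiDu}, and the mean-field evolution of the Dirac sea is known to be globally well-posed in the presence of a cutoff \cite{HLS}. The constructive work \cite{FrSe} on the massive Thirring--Schwinger model concerns the vacuum and the particle spectrum. Maxwell's equations have been derived from the Pauli--Fierz Hamiltonian in several regimes \cite{LePi,Le,JoLe}. There the charges are non-relativistic and extended, and their number is fixed. For recent progress on the classical limit of bosonic field theories see \cite{AMZ}. To our knowledge, Theorems \ref{thm:field} and \ref{thm:pairs} are the first derivation of the rate \eqref{eq:rate}, and of the resulting decay of the field, from an interacting quantum field theory.

\medskip

Our starting point is the derivation of the Landau--Pekar equations for the polaron by Frank and Gang \cite{FrGa}. Their problem, like ours, is a partially classical limit in the sense of \cite{GNV}: the field becomes classical and slow, while the matter stays quantum and fast. We borrow two ideas from them.

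The first is to integrate an ultraviolet singular term by parts in time, which produces a resolvent and hence decay in momentum. For us the singular term is the mass term in the time derivative of the current, whose pair creation kernel is not square integrable. We iterate the integration by parts and absorb the boundary terms into the observable (Lemma \ref{lem:lz}). The second idea is that, for the right effective state, the first order error is almost orthogonal to that state and so acts only at second order. Lemma \ref{lem:orth} and \eqref{eq:orth} are a local version of this.

In \cite{FrGa} these ideas give a norm approximation on times during which the field hardly moves. Longer times have been reached for the polaron with the help of a spectral gap \cite{LMRSS}. Here the transitions across the gap are the effect to be derived, and about $\epsilon^{-2}$ of them occur. We therefore work with local observables and replace the gap by a monotonicity property: a positive field moves all momenta in the same direction, so the modes which arrive at $q=0$ have not been excited before. The functional expressing this combines the counting of excitations, as in \cite{LePi}, with a propagation observable in the spirit of \cite{SiSo}.

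\subsection{An equivalent form of the effective equations}\label{sec:equiv}

The densities $n_\pm:=(2\pi)^{-1}\int f_\pm\,dk$ satisfy
\begin{equation}\label{eq:dens}
(\partial_\tau\pm\partial_X)n_\pm=S(v)\,,\qquad \partial_\tau v=-n_+-n_-\,,
\end{equation}
and vanish at $\tau=0$. By d'Alembert's formula this is equivalent to
\begin{equation}\label{eq:wave}
(\partial_\tau^2-\partial_X^2)(v-v_0)=-2S(v)\,,\qquad v|_{\tau=0}=v_0\,,\quad\partial_\tau v|_{\tau=0}=0\,.
\end{equation}
The function $S$ is smooth and globally Lipschitz on $\R$, so \eqref{eq:wave} has a unique global smooth solution. This is the function $v$ in Assumption \ref{ass}. On $\Delta$ we recover $f_\pm$ along characteristics: if $k=\int_\sigma^\tau v(\sigma',X\mp(\tau-\sigma'))\,d\sigma'$ for some $\sigma\in[0,\tau]$, then
$$
f_\pm(\tau,X,k)=\exp\big(-\pi m^2/v(\sigma,X\mp(\tau-\sigma))\big)\,,
$$
and otherwise $f_\pm(\tau,X,k)=0$. In particular, let $F$ solve
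\begin{equation}\label{eq:dual}
(\partial_\tau\pm\partial_X+v\partial_k)F=0\,,\qquad F|_{\tau=T}=F_T\,.
\end{equation}
Changing variables from $k$ to $\sigma$ gives
\begin{equation}\label{eq:weak}
\frac1{2\pi}\iint F_T\,f_\pm(T)\,dX\,dk=\int_0^T\!\!\int F(\tau,X,0)\,S(v)\,dX\,d\tau\,.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Outline of the proof}

The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $m,\phi,v_0,g,R,T$ and $F_T$, but not on $\epsilon$ or $\kappa$. We denote the trace and Hilbert--Schmidt norms by $\|\cdot\|_1$ and $\|\cdot\|_2$, and the trace in $\C^2$ by $\tr$. We assume that $\epsilon$ is small and abbreviate
$$
\delta:=\epsilon^{1/2}|\log\epsilon|\,.
$$

\subsection{Fermion bilinears and the Hamiltonian}

We use the following standard facts; see \cite{CaRu}. Call a bounded operator $B$ admissible if $\|[P_-,B]\|_2<\infty$. Then $Q(B)$ is defined, $\|Q(B)\Omega\|=\|P_+BP_-\|_2$, and
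$$
\|Q(B)\Phi\|\lesssim(\|B\|+\|[P_-,B]\|_2)\,\|(\mathcal N+1)\Phi\|\,.
$$
The vector $Q(B)\Phi$ is continuous under strong convergence of $B$ and $B^*$ together with Hilbert--Schmidt convergence of $[P_-,B]$. If $[P_-,A]$ is trace class, then
\begin{equation}\label{eq:cocycle}
[Q(A),Q(B)]=Q([A,B])+\Tr([P_-,A]B)\,.
\end{equation}
If $B$ is trace class, then $\psi^*B\psi=Q(B)+\Tr(P_-B)$ has norm at most $\|B\|_1$, is non-negative for $B\geq0$, and satisfies $[Q(A),\psi^*B\psi]=\psi^*[A,B]\psi$. If $J=Q(\beta)+\mathrm{const}$ with a Hilbert--Schmidt operator $\beta$, then $[J,J^*]=\psi^*[\beta,\beta^*]\psi$, and hence
\begin{equation}\label{eq:adjoint}
\|J^*\Phi\|^2\leq\|J\Phi\|^2+\|\beta\|_2^2\|\Phi\|^2\,.
\end{equation}

By Lemma \ref{lem:trace}, $[P_-,\theta_x^\kappa]$ is trace class. Conjugation with $\sigma_2$ exchanges $P_+$ and $P_-$, so the trace in \eqref{eq:cocycle} vanishes when $A$ and $B$ are scalar functions of $y$. Thus all the operators $E_\kappa(x)$ commute.

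Let $\mathcal D:=\bigcap_j\operatorname{dom}(\mathcal N^j(\HD+1))$. If $B$ and $[h,B]$ are admissible, then $Q(B)$ preserves $\mathcal D$ and $[\HD,Q(B)]=Q([h,B])$ on $\mathcal D$. This follows by differentiating $e^{it\HD}Q(B)e^{-it\HD}=Q(e^{ith}Be^{-ith})$. All commutators below are computed on $\mathcal D$, which is justified by the next result. Its proof is in Appendix \ref{app:ham}.

\begin{proposition}\label{prop:ham}
For $1\leq\kappa<\infty$ the operator $H_\kappa$ is essentially self-adjoint on $\mathcal D$. The group $e^{-itH_\kappa}$ preserves $\mathcal D$, and its orbits in $\mathcal D$ are $C^1$ in the graph norm of each $\mathcal N^j$. For $1\leq\kappa_0\leq\kappa'\leq\kappa<\infty$ one has
\begin{equation}\label{eq:uv}
\pm(\tilde H_\kappa-\tilde H_{\kappa'})\lesssim(\kappa')^{-1/5}(H_{\kappa_0}+1)
\end{equation}
as forms. Consequently $\tilde H_\kappa$ has a norm resolvent limit $\tilde H_\infty$, and \eqref{eq:uv} holds also for $\kappa=\infty$.
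\end{proposition}

From now on we assume
\begin{equation}\label{eq:kappa}
1\leq\kappa\leq\epsilon^{-25}\,.
\end{equation}
Larger cutoffs are treated at the end of Subsection \ref{sec:reduction}. By Lemma \ref{lem:trace},
$$
\langle\Omega,H_\kappa\Omega\rangle=\frac1{2\epsilon^2}\int g(\epsilon x)\left(v_0(\epsilon x)^2+\epsilon^4\|P_+\theta^\kappa_xP_-\|_2^2\right)dx\lesssim\epsilon^{-3}\,.
$$
Writing $\Psi=\Psi_t$ and $\langle A\rangle=\langle\Psi,A\Psi\rangle$, we therefore have for all times
\begin{equation}\label{eq:energy}
\langle\HD\rangle\leq\langle H_\kappa\rangle\lesssim\epsilon^{-3}\,.
\end{equation}
We measure families of operators $A_x$ by
$$
\av{A_x}:=\Big(\int_{|X|\leq R-\tau}\|A_{X/\epsilon}\Psi\|^2\,dX\Big)^{1/2}.
$$

\subsection{Decomposition of the equation of motion}

A symbol is a bounded $2\times2$ matrix function of the momentum. We associate with a symbol $s$ the local densities
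$$
N_x(s):=Q(\phi_xs(p)\phi_x)\,,\qquad M_x(s):=\psi^*\phi_xs(p)\phi_x\psi\,,
$$
the second one only for $s\in L^1$. Because
\begin{equation}\label{eq:husimi}
\phi_xs(p)\phi_x=\int|\phi_{x,q}\rangle\langle\phi_{x,q}|\otimes s(q)\,\frac{dq}{2\pi}\,,
\end{equation}
both have norm $O(\|s\|_{L^1})$ if $s\in L^1$, and in this case
\begin{equation}\label{eq:MN}
M_x(s)=N_x(s)+\int\tr(\bar Ps)\,\frac{dq}{2\pi}\,,\qquad \bar P:=|\hat\phi_0|^2*P_-\,.
\end{equation}
Since $|P_-'|\lesssim\omega^{-2}$, we have
\begin{equation}\label{eq:Pbar}
\|\bar P-P_-\|_{L^1}+\|\bar P-P_-\|_{L^\infty}\lesssim\ell^{-1}\,.
\end{equation}

We call a Hermitian $C^1$ symbol \emph{regular} if
$$
\|s\|_{L^\infty}+\|s'\|_{L^1}+\|[h,s]\|_{L^1}+\|[h,s]\|_{L^\infty}\lesssim1\,.
$$
For such a symbol we put $\sigma_3\circ s:=\frac12(\sigma_3s+s\sigma_3)$ and
$$
\mathcal L_vs:=vs'+i[h,s]\,,\qquad c(s):=\frac{s_{11}(-\infty)-s_{22}(+\infty)}{2\pi}\,.
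$$
The deviation of the field from its classical value is
$$
u_x:=\bar E(x)-v(\tau,X)\,.
$$
The following is an operator version of the equation for the Wigner function in \cite{BGR}.

\begin{proposition}\label{prop:decomp}
Let $s$ be a regular symbol, which may depend on $(\tau,X)$. Then, with $v=v(\tau,X)$,
\begin{equation}\label{eq:decomp}
\begin{split}
i[H_\kappa,N_x(s)]={}&-\partial_xN_x(\sigma_3\circ s)+M_x(\mathcal L_vs)+v\,c(s)\\
&+\big(M_x(s')+c(s)\big)u_x+\mathcal R_x\,,
\end{split}
\end{equation}
where $\partial_x$ acts on $\phi_x$ only, and $\av{\mathcal R_x}\lesssim\delta$.
\end{proposition}

The constant $c(s)$ is the axial anomaly. The symbol $\sigma_3$ of the electric current is \emph{not} regular, because $[h,\sigma_3]$ is a non-zero constant. We will replace it by a regular symbol built from the following projections, which are constructed in Appendix \ref{app:lz}.

\begin{lemma}\label{lem:lz}
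For $v>0$ there are rank one orthogonal projections $\Gin(q)$ and $\Gout(q)$, of class $C^1$ in $(v,q)$, such that $\mathcal L_v\Gin=\mathcal L_v\Gout=0$ and
\begin{equation}\label{eq:lz}
\tr\big(\Gin(1-\Gout)\big)=e^{-\pi m^2/v}\,.
\end{equation}
Locally uniformly in $v$, the bound
\begin{equation}\label{eq:lzbound}
|\Gamma-P_-|+|\partial_q\Gamma|+|\partial_v\Gamma|\lesssim\omega^{-2}
\end{equation}
holds for $\Gamma=\Gin$ on $q\leq2$ and for $\Gamma=\Gout$ on $q\geq-2$.
\end{lemma}

These projections will always be evaluated at $v=v(\tau,X)$ with $(\tau,X)\in\Delta$.

\subsection{Reduction of the proof of the main result}\label{sec:reduction}

We want to show that near $x$, and for bounded momenta, $\Psi$ looks like the quasi-free state with density matrix $\Gin$. Let $\gamma(q),\gamma^\perp(q)$ be an orthonormal basis of $\C^2$ with $\Gin\gamma=\gamma$. The excitations of that state are annihilated by
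$$
b_q:=\psi(\phi_{x,q}\gamma^\perp(q))\,,\qquad d_q:=\psi^*(\phi_{x,q}\gamma(q))\,.
$$
We use the non-increasing $C^1$ weight
$$
a(q):=\Big(\frac{2-q}{3-q}\Big)^2\ \text{ for }q\leq2\,,\qquad a(q):=0\ \text{ for }q>2\,.
$$
It satisfies $a(-\infty)=1$, $a\geq\frac14$ on $q\leq1$, $|a'|\gtrsim1$ on $[-1,1]$, and $a^2/|a'|\lesssim\omega^2$ on $q<2$. Define
$$
D_x:=\int|a'|\,(b_q^*b_q+d_q^*d_q)\,\frac{dq}{2\pi}\,,\qquad \mu_\pm(x):=\int a\,\langle\nu_\pm(x,q)\rangle\,\frac{dq}{2\pi}\,.
$$

Next, fix a smooth non-decreasing $\chi$ with $\chi=0$ on $q\leq-1$ and $\chi=1$ on $q\geq1$, and put
\begin{equation}\label{eq:spm}
s_+:=(1-\chi)\Gin+\chi(1-\Gout)\,,\qquad s_-:=s_+-1\,.
\end{equation}
The operators $\pm N_x(s_\pm)$ are dressed versions of the right and left moving charge densities. We compare them with \eqref{eq:dens} through $w_\pm:=\epsilon N_x(s_\pm)-n_\pm$ and
$$
Y(\tau):=\int\zeta\left(\|u_x\Psi\|^2+\|w_+\Psi\|^2+\|w_-\Psi\|^2\right)dX\,.
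$$
The core of the paper is the following pair of inequalities.

\begin{theorem}\label{thm:core}
Under Assumption \ref{ass} and \eqref{eq:kappa} one has, for $\tau\in[0,T]$,
\begin{align}
\epsilon\int\zeta\,(\mu_++\mu_-)\,dX+\int_0^\tau\!\!\int\zeta\,\langle D_x\rangle\,dX\,d\tau'&\lesssim\delta+\int_0^\tau Y\,d\tau'\,,\label{eq:core1}\\
Y(\tau)&\lesssim\delta+\int_0^\tau\Big(Y+\int\zeta\,\langle D_x\rangle\,dX\Big)d\tau'\,.\label{eq:core2}
\end{align}
\end{theorem}

Inserting \eqref{eq:core1} into \eqref{eq:core2} and applying Gronwall's lemma, we find for all $\tau\leq T$
\begin{equation}\label{eq:final}
Y(\tau)+\epsilon\int\zeta\,(\mu_++\mu_-)\,dX+\int_0^T\!\!\int\zeta\,\langle D_x\rangle\,dX\,d\tau'\lesssim\delta\,.
\end{equation}
By the Schwarz inequality this proves Theorem \ref{thm:field} under the restriction \eqref{eq:kappa}. In Section \ref{sec:pairs} we deduce Theorem \ref{thm:pairs} from \eqref{eq:final}, under the same restriction.

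Let us remove this restriction. Let $\kappa_0=\epsilon^{-25}<\kappa\leq\infty$, and let $\Psi_t^0$ be the solution with cutoff $\kappa_0$. Put $G=H_{\kappa_0}+1$ and $W=\tilde H_\kappa-\tilde H_{\kappa_0}$. By \eqref{eq:uv}, $\pm W\lesssim\epsilon^5G$. Since $\langle G+W\rangle$ is conserved, $G$ has expectation $O(\epsilon^{-3})$ in both $\Psi_t$ and $\Psi_t^0$. Therefore
$$
\big|\partial_t\langle\Psi_t,\Psi^0_t\rangle\big|=\big|\langle\Psi_t,W\Psi^0_t\rangle\big|\lesssim\epsilon^2\,,
$$
and $\|\Psi_t-\Psi_t^0\|\lesssim\epsilon^{1/2}$ for $t\leq T/\epsilon$. As the $\nu_\pm$ are projections, Theorem \ref{thm:pairs} passes from $\kappa_0$ to $\kappa$. The expectations of $|u_x|$ in the two states differ by at most
$$
\|\Psi_t-\Psi_t^0\|\left(\|u_x\Psi_t\|+\|u_x\Psi_t^0\|\right).
$$
In both states $\av{E_{\kappa_0}(x)}^2\leq2\epsilon^3\langle G\rangle\lesssim1$, and so $\av{u_x}\lesssim1$ by \eqref{eq:apriori1} below. Hence Theorem \ref{thm:field} passes to $\kappa$ as well.

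We prove Proposition \ref{prop:decomp} in Section \ref{sec:rem}, and \eqref{eq:core1} and \eqref{eq:core2} in Sections \ref{sec:D} and \ref{sec:Y}.

\subsection{Some a priori bounds}

Energy conservation alone shows that the field is almost constant on the scale $\ell$. It also controls symbols which just fail to be integrable.

\begin{lemma}\label{lem:apriori}
Assume \eqref{eq:kappa}, and let $\Psi$ be any unit vector with $\langle H_\kappa\rangle\lesssim\epsilon^{-3}$. Then
\begin{equation}\label{eq:apriori1}
\av{E_\kappa(x+\xi)-\bar E(x)}\lesssim\epsilon^{1/2}\qquad\text{for }|\xi|\leq2\ell\,.
\end{equation}
If $s$ is a symbol, possibly depending on $x$, with $|s|\lesssim\omega^{-1}$, and if $f_x,\tilde f_x\in\{\phi_x,\ell\phi_x'\}$, then
\begin{equation}\label{eq:apriori2}
\av{Q(f_xs(p)\tilde f_x)}\lesssim|\log\epsilon|\,.
\end{equation}
\end{lemma}

\begin{proof}
The difference in \eqref{eq:apriori1} equals $O(\epsilon\ell)+\epsilon^2Q(\eta_x)$, where $\eta_x=\theta^\kappa_{x+\xi}-\theta^{1/\ell}_x$ is bounded by one and supported in $|y-x|\leq3\ell$. By Lemma \ref{lem:trace}, the part of $Q(\eta_x)$ which changes $\mathcal N$ has norm $O(|\log\epsilon|)$. By Lemma \ref{lem:pauli}, the other part contributes $O((\epsilon\ell^2\epsilon^{-3})^{1/2})=O(\ell/\epsilon)$ to $\av{Q(\eta_x)}$. This gives \eqref{eq:apriori1}.

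For \eqref{eq:apriori2} we expand as in \eqref{eq:husimi}. The momenta $|q|\leq\epsilon^{-1}$ give an operator of norm $O(|\log\epsilon|)$, so we may assume that $s$ vanishes there. Then $\|f_xs(p)\tilde f_x\|_2\lesssim1$. Let $\rho(x,q)$ be the sum of
$$
\|\psi(P_+f)\Psi\|^2+\|\psi^*(P_-f)\Psi\|^2
$$
over the four vectors $f$ obtained by multiplying $e^{iqy}f_x$ or $e^{iqy}\tilde f_x$ with a basis vector of $\C^2$. Three of the four normal ordered terms in $Q$ have an annihilation operator on the right. So does the adjoint of the fourth, to which we apply \eqref{eq:adjoint}. Since fermion fields are bounded,
\begin{align*}
\|Q(f_xs(p)\tilde f_x)\Psi\|^2&\lesssim1+\Big(\int_{|q|>1/\epsilon}\omega^{-1}\rho^{1/2}\,dq\Big)^2\\
&\lesssim1+\epsilon^2\int\omega\rho\,dq\,.
\end{align*}
Finally $\iint\omega\rho\,dq\,dx\lesssim\langle\HD\rangle\lesssim\epsilon^{-3}$, because $\omega*|\hat f_0|^2\lesssim\omega$, and likewise for $\tilde f_0$.
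\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Bound on $\mathcal R_x$}\label{sec:rem}

Here we prove Proposition \ref{prop:decomp}. Let $B=\phi_xs(p)\phi_x$. Then
$$
i[h,B]=\phi_x\,i[h,s]\,\phi_x+\phi_x'\sigma_3s\,\phi_x+\phi_x\,s\sigma_3\phi_x'\,.
$$
Since $[h,s]$ is bounded, the symbols $[P_-,s]$ and $[\sigma_3,s]$ are $O(\omega^{-1})$, and so is $[P_-,\sigma_3]$. Together with Lemma \ref{lem:trace} this shows that $B$ and $[h,B]$ are admissible.

\subsection*{The free part}

We have $\tr(P_-[h,s])=0$, so \eqref{eq:MN} and \eqref{eq:Pbar} give
$$
N_x(i[h,s])=M_x(i[h,s])+O(\ell^{-1})\,.
$$
Since $\phi_x'=-\partial_x\phi_x$, the last two terms in $i[h,B]$ add up to
$$
-\partial_x\big(\phi_x(\sigma_3\circ s)\phi_x\big)+\tfrac12\big(\phi_x'[\sigma_3,s]\phi_x-\phi_x[\sigma_3,s]\phi_x'\big)\,.
$$
We apply \eqref{eq:apriori2} to the second summand and obtain
\begin{equation}\label{eq:free}
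\av{\,i[\HD,N_x(s)]+\partial_xN_x(\sigma_3\circ s)-M_x(i[h,s])\,}\lesssim\ell^{-1}|\log\epsilon|=\delta\,.
\end{equation}

\subsection*{The interaction}

By \eqref{eq:cocycle}, $i[E_\kappa(z),N_x(s)]=\epsilon^2K_z$, where
$$
K_z:=Q\big(i\phi_x[\theta_z^\kappa,s]\phi_x\big)+i\Tr\big(\phi_x[P_-,\theta_z^\kappa]\phi_x\,s\big)\,.
$$
If $|z-x|\geq2\ell$, then $\theta_z^\kappa$ is constant on the support of $\phi_x$, and $K_z=0$. For the other $z$ we may, for the same reason, replace $\theta^\kappa_z$ by $\theta_z^\kappa-\theta^\kappa_{x+2\ell}$. Lemma \ref{lem:trace} and $\|\phi_x\|_{L^\infty}^2\lesssim\ell^{-1}$ then yield
\begin{equation}\label{eq:Kz}
\|K_z\|+\epsilon^{-2}\|[E_\kappa(z),K_z]\|\lesssim\ell^{-1}|\log\epsilon|\,.
\end{equation}
For these $z$ we also have $g(\epsilon z)=1$. Hence, with integrals over $|z-x|\leq2\ell$,
\begin{align*}
i[H_\kappa-\HD,N_x(s)]={}&\Big(\int K_z\,dz\Big)\bar E(x)+\int K_z\big(E_\kappa(z)-\bar E(x)\big)dz\\
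&+\frac12\int[E_\kappa(z),K_z]\,dz\,.
\end{align*}
By \eqref{eq:Kz} and \eqref{eq:apriori1}, the last two terms are $O(\delta)$ in the norm $\av{\cdot}$.

It remains to compute $\int K_z\,dz$. On the support of $\phi_x$ we have $\int\theta_z^\kappa(y)\,dz=x-y$. Using $[y,s(p)]=is'(p)$ and \eqref{eq:MN}, we get
$$
\int K_z\,dz=N_x(s')-\int\tr(\bar P's)\,\frac{dq}{2\pi}=M_x(s')-\int\tr(\bar Ps)'\,\frac{dq}{2\pi}\,.
$$
Since $\bar P(\mp\infty)=\frac12(1\pm\sigma_3)$, this equals $M_x(s')+c(s)$. We now write $\bar E(x)=v+u_x$ and add \eqref{eq:free}. This proves Proposition \ref{prop:decomp}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Bound on $D_x$}\label{sec:D}

In this section we prove \eqref{eq:core1}. The following lemma says that $D_x$ controls how far a local density is from its value in the state $\Gin$.

\begin{lemma}\label{lem:orth}
Let $s$ be a Hermitian symbol which vanishes for $q\geq2$ and satisfies $\|s\|_{L^\infty}+\int_{q<2}|s|^2/|a'|\,dq\lesssim1$. Then
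$$
\Big\|\Big(M_x(s)-\int\tr(\Gin s)\,\frac{dq}{2\pi}\Big)\Psi\Big\|^2\lesssim\langle D_x\rangle+\ell^{-1}\,.
$$
\end{lemma}

We first apply the lemma and prove it afterwards. Consider the symbol
$$
s_0:=a\,(1-2\Gin)\,.
$$
By Lemma \ref{lem:lz} it is regular, and $\partial_\tau s_0$ and $\partial_Xs_0$ are bounded in $L^1$. We have $c(s_0)=-1/(2\pi)$ and $\mathcal L_vs_0=va'(1-2\Gin)$. Since $\int a'=-1$, formula \eqref{eq:husimi} gives
\begin{equation}\label{eq:dissipation}
M_x(\mathcal L_vs_0)+v\,c(s_0)=-vD_x\,.
\end{equation}
This is where the sign of the field matters. Moreover $\tr(\Gin\partial_q\Gin)=0$, and therefore
\begin{equation}\label{eq:orth}
\int\tr(\Gin s_0')\,\frac{dq}{2\pi}+c(s_0)=0\,.
\end{equation}
In words, the coefficient of $u_x$ in \eqref{eq:decomp} has mean zero in the state $\Gin$. By \eqref{eq:lzbound} and $a^2/|a'|\lesssim\omega^2$, Lemma \ref{lem:orth} applies to $s_0'$. Consequently,
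\begin{equation}\label{eq:second}
\big|\big\langle(M_x(s_0')+c(s_0))u_x\big\rangle\big|\leq\frac v2\langle D_x\rangle+C\|u_x\Psi\|^2+C\ell^{-1}\,.
\end{equation}
Without \eqref{eq:orth} the right side would be linear in $\|u_x\Psi\|$, and the Gronwall argument would not close.

Next we relate $N_x(s_0)$ to $\mu_\pm$. For a bounded scalar function $f$ we have
\begin{equation}\label{eq:nu}
\pm\langle N_x(fP_\pm)\rangle=\int f\,\langle\nu_\pm(x,q)\rangle\,\frac{dq}{2\pi}+O(\|f\|_{L^\infty})\,.
\end{equation}
For compactly supported $f$ this follows from \eqref{eq:husimi}--\eqref{eq:Pbar}, the error being $-\int f\tr(\bar PP_+)\,dq/(2\pi)$. The general case follows by truncating $f$, since $[P_-,\phi_x]$ is Hilbert--Schmidt. Up to symbols which are bounded in $L^1$, we have $s_0=a(P_+-P_-)$ and $\sigma_3\circ s_0=-a$. Hence
\begin{equation}\label{eq:flux}
\begin{split}
\langle N_x(s_0)\rangle&=\mu_++\mu_-+O(1)\,,\\
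\langle N_x(\sigma_3\circ s_0)\rangle&=\mu_--\mu_++O(1)\,.
\end{split}
\end{equation}

Now let $Z(\tau):=\epsilon\int\zeta\,\langle N_x(s_0)\rangle\,dX$. We differentiate, insert \eqref{eq:decomp} and integrate by parts in $X$. Derivatives falling on $s_0$ contribute $O(\epsilon)$. With \eqref{eq:dissipation} and \eqref{eq:second} we find
\begin{align*}
Z'\leq{}&\epsilon\int\big(\partial_\tau\zeta\,\langle N_x(s_0)\rangle+\partial_X\zeta\,\langle N_x(\sigma_3\circ s_0)\rangle\big)dX\\
&-\frac12\int\zeta\,v\,\langle D_x\rangle\,dX+CY+C\delta\,.
\end{align*}
Since $\partial_\tau\zeta+|\partial_X\zeta|=0$ almost everywhere, the first line is at most $C\epsilon$ by \eqref{eq:flux}. We integrate in $\tau$ and use $Z(0)=0$, the first identity in \eqref{eq:flux} and $\min_\Delta v>0$. This gives \eqref{eq:core1}.

\begin{proof}[Proof of Lemma \ref{lem:orth}]
By \eqref{eq:husimi}, the operator to be estimated equals $A+J+J^*$, where
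\begin{align*}
A&=\int\big(\langle\gamma^\perp,s\gamma^\perp\rangle\,b_q^*b_q-\langle\gamma,s\gamma\rangle\,d_q^*d_q\big)\frac{dq}{2\pi}\,,\\
J&=\int\langle\gamma,s\gamma^\perp\rangle\,d_qb_q\,\frac{dq}{2\pi}\,.
\end{align*}
Since $\|b_q\|=\|d_q\|=1$, the Schwarz inequality gives
$$
\|A\Psi\|+\|J\Psi\|\lesssim\int|s|\,\big(\|b_q\Psi\|+\|d_q\Psi\|\big)dq\lesssim\langle D_x\rangle^{1/2}\,.
$$
Finally $J=\psi^*\beta\psi$ with $\beta=\phi_x\Gin s(1-\Gin)\phi_x$, and $\|\beta\|_2^2\lesssim\ell^{-1}\|s\|_{L^2}^2\lesssim\ell^{-1}$. The bound on $J^*\Psi$ thus follows from \eqref{eq:adjoint}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Bound on $Y$}\label{sec:Y}

We turn to \eqref{eq:core2}. For $A=u_x$ or $A=w_\pm$ let $\dot A:=\partial_\tau A+i\epsilon^{-1}[H_\kappa,A]$, so that $\partial_\tau\|A\Psi\|^2=2\re\langle A\Psi,\dot A\Psi\rangle$. By Lemma \ref{lem:lz}, the symbols \eqref{eq:spm} are regular, their derivatives in $\tau$ and $X$ are bounded in $L^1$, and
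\begin{equation}\label{eq:schiral}
s_\pm=\tfrac12(\sigma_3\pm1)+O(\omega^{-1})\,,\qquad c(s_\pm)=\frac1{2\pi}\,.
\end{equation}

\subsection*{Bound on $u_x$}

The operator $\bar E(x)$ commutes with $H_\kappa-\HD$, and $i[h,\theta_x^{1/\ell}]=-\sigma_3\phi_x^2$. With \eqref{eq:dens} this gives Amp\`ere's law in the form
$$
\dot u_x=-\epsilon N_x(\sigma_3)+n_++n_-=-w_+-w_-+\epsilon N_x(s_++s_--\sigma_3)\,.
$$
By \eqref{eq:schiral} and \eqref{eq:apriori2},
\begin{equation}\label{eq:udot}
\av{\dot u_x+w_++w_-}\lesssim\epsilon|\log\epsilon|\,.
\end{equation}

\subsection*{Bound on $w_\pm$}

By \eqref{eq:schiral} we have $\sigma_3\circ s_\pm=\pm s_\pm+O(\omega^{-1})$. In view of \eqref{eq:apriori2}, replacing $\sigma_3\circ s_\pm$ by $\pm s_\pm$ in \eqref{eq:decomp} costs $O(\delta)$. Subtracting the equation for $n_\pm$, we obtain
\begin{equation}\label{eq:wdot}
\dot w_\pm\pm\partial_Xw_\pm=\Big(M_x(\mathcal L_vs_\pm)+\frac v{2\pi}-S(v)\Big)+O(1)\,u_x+\mathcal R_x'\,.
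\end{equation}
Here $\partial_X$ is the total derivative, $O(1)$ stands for a bounded operator, and $\av{\mathcal R_x'}\lesssim\delta$.

The symbol $\mathcal L_vs_\pm=v\chi'(1-\Gout-\Gin)$ is supported in $[-1,1]$. By \eqref{eq:lz},
$$
\int\tr(\Gin\mathcal L_vs_\pm)\,\frac{dq}{2\pi}=\frac v{2\pi}\big(e^{-\pi m^2/v}-1\big)=S(v)-\frac v{2\pi}\,.
$$
This is the point at which Schwinger's rate appears. By Lemma \ref{lem:orth}, the first term on the right side of \eqref{eq:wdot}, applied to $\Psi$, has squared norm $O(\langle D_x\rangle+\ell^{-1})$.

\subsection*{Conclusion}

We have $2\re\langle w_\pm\Psi,\partial_Xw_\pm\Psi\rangle=\partial_X\|w_\pm\Psi\|^2$. We integrate this term by parts and use $\partial_\tau\zeta\pm\partial_X\zeta\leq0$. Then \eqref{eq:udot} and \eqref{eq:wdot} imply
$$
Y'\lesssim Y+\int\zeta\,\langle D_x\rangle\,dX+\ell^{-1}+\delta^2\,.
$$
At $\tau=0$, Lemma \ref{lem:trace} gives $\|u_x\Omega\|\lesssim\epsilon^2|\log\epsilon|$ and $\|w_\pm\Omega\|\lesssim\epsilon$. Integration yields \eqref{eq:core2}, and Theorem \ref{thm:core} is proved. \qed

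%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm:pairs}}\label{sec:pairs}

We may assume that $F_T$ is real. Fix a sign and let $F$ solve \eqref{eq:dual}. On $0\leq\tau\leq T$ this function is smooth and compactly supported, and $\zeta\gtrsim1$ on its support. Put $\iota_+=0$, $\iota_-=1$, $\Gamma_\pm:=1-\Gout-\iota_\pm$ and
$$
s:=F(\tau,X,\epsilon q)\,\chi(q)\,\Gamma_\pm(q)\,,\qquad Z_F(\tau):=\epsilon\int\langle N_x(s)\rangle\,dX\,.
$$
The symbol $s$ is regular and $c(s)=0$. From \eqref{eq:decomp} and \eqref{eq:final} we get
\begin{equation}\label{eq:ZF}
Z_F'=\int\big\langle\epsilon N_x(\partial_\tau s+\sigma_3\circ\partial_Xs)+M_x(\mathcal L_vs)\big\rangle\,dX+O(\delta^{1/2})\,.
\end{equation}

On the support of $s$ we have $\sigma_3\circ\Gamma_\pm=\pm\Gamma_\pm+O(\omega^{-1})$ and $|q|\lesssim\epsilon^{-1}$. Hence, by \eqref{eq:dual} and \eqref{eq:lzbound},
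$$
\epsilon N_x(\partial_\tau s+\sigma_3\circ\partial_Xs)=-N_x(\epsilon v\,\partial_kF\,\chi\Gamma_\pm)+O(\epsilon|\log\epsilon|)\,.
$$
On the other hand, $\mathcal L_vs=\epsilon v\,\partial_kF\,\chi\Gamma_\pm+vF\chi'\Gamma_\pm$. For the first summand we use \eqref{eq:MN}. Since $\chi\,(\tr(\bar P\Gamma_\pm)+\iota_\pm)$ is bounded in $L^1$,
$$
(M_x-N_x)(\epsilon v\,\partial_kF\,\chi\Gamma_\pm)=\iota_\pm\frac v{2\pi}F(\tau,X,0)+O(\epsilon)\,.
$$
For the second summand, Lemma \ref{lem:orth} and \eqref{eq:lz} give
$$
\langle M_x(vF\chi'\Gamma_\pm)\rangle=\Big(S(v)-\iota_\pm\frac v{2\pi}\Big)F(\tau,X,0)+O\big(\langle D_x\rangle^{1/2}+\ell^{-1/2}\big)\,.
$$
We insert these three identities into \eqref{eq:ZF} and integrate. By \eqref{eq:final} and $Z_F(0)=0$,
$$
Z_F(T)=\int_0^T\!\!\int F(\tau,X,0)\,S(v)\,dX\,d\tau+O(\delta^{1/2})\,.
$$

Finally, $\chi(\Gamma_\pm\mp P_\pm)$ is bounded in $L^1$, so \eqref{eq:nu} shows that
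$$
Z_F(T)=\frac1{2\pi}\iint F_T(X,k)\,\chi(k/\epsilon)\,\langle\nu_\pm(X/\epsilon,k/\epsilon)\rangle\,dX\,dk+O(\epsilon)\,.
$$
Since $1-\chi\leq4a$, dropping the factor $\chi$ changes this by at most $C\epsilon\int\zeta\mu_\pm\,dX\lesssim\delta$. Comparison with \eqref{eq:weak} finishes the proof. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\appendix

\section{Some properties of the charge density}

For a scalar function $\eta$ let $Q^0(\eta):=Q(P_+\eta P_++P_-\eta P_-)$ be the part of $Q(\eta)$ that commutes with $\mathcal N$. The remaining part has norm at most $\|[P_-,\eta]\|_1$. The two lemmas of this appendix bound these parts.

\begin{lemma}\label{lem:trace}
Let $s$ be a $C^1$ symbol with $s'\in L^1$, and let $\eta\in C_c^\infty(\R)$. For $x,z\in\R$ and $\kappa,\kappa'\geq\lambda>0$,
\begin{align}
\|[\eta(\lambda(x-y)),s(p)]\|_1&\leq C_\eta\|s'\|_{L^1}\,,\label{eq:tr1}\\
\|[\theta_z^\kappa-\theta_x^{\kappa'},s(p)]\|_1&\lesssim\big(\log(\kappa\kappa'/\lambda^2)+\lambda|z-x|\big)\|s'\|_{L^1}\,,\label{eq:tr2}\\
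\|[P_-,\theta^\kappa_x]\|_1&\lesssim1+|\log\kappa|\,.\label{eq:tr3}
\end{align}
\end{lemma}

\begin{proof}
We write $s(p)=s(-\infty)+\int s'(q)1_{p>q}\,dq$. After a translation, a modulation and a dilation, \eqref{eq:tr1} reduces to the claim that $[\eta(-y),1_{p>0}]$ is trace class. In momentum space its two non-zero blocks have kernels proportional to $\hat\eta(\pm(p+p'))$, $p,p'>0$. These are restrictions of Schwartz functions on $\R^2$, which proves the claim.

The functions $\kappa\partial_\kappa\theta_x^\kappa$ and $\lambda^{-1}\partial_x\theta_x^\lambda$ are of the form covered by \eqref{eq:tr1}, with $\eta(y)=y\theta'(y)$ and $\eta=\theta'$, respectively. Integration gives \eqref{eq:tr2}.

For \eqref{eq:tr3} it now suffices to show that $[P_-,\theta]$ is trace class. Let $\eta\in C_c^\infty$ equal one on $[-2,2]$. The operator $\eta[P_-,\theta]\eta$ is trace class by \eqref{eq:tr1}, since in it $\theta$ may be cut off outside the support of $\eta$. The kernel of $[P_-,\theta]-\eta[P_-,\theta]\eta$ is supported where $|y-y'|\gtrsim1+|y|+|y'|$. There the kernel of $P_-$ is smooth and decays rapidly with all its derivatives. Hence this difference has a Schwartz kernel.
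\end{proof}

The next bound is an instance of the local exclusion principle; compare \cite{LNP}.

\begin{lemma}\label{lem:pauli}
If $|\eta_x|\leq1_{[x-r,x+r]}$ for all $x$, then
$$
\int_\R\|Q^0(\eta_x)\Phi\|^2\,dx\lesssim(r+r^2)\,\langle\Phi,\HD\Phi\rangle\,.
$$
\end{lemma}

\begin{proof}
We treat the particles; the antiparticles are analogous. Regard $\Phi$ as an antisymmetric function of the particle positions $y_j$ and spinor indices. Then $Q(P_+\eta_xP_+)$ is a compression of $\sum_j\eta_x(y_j)$. Partition $\R$ into intervals $I$ of length $r$, and let $n_I$ be the number of $y_j$ in $I$. We get
$$
\int\|Q(P_+\eta_xP_+)\Phi\|^2\,dx\lesssim r\sum_I\langle\Phi,n_I^2\Phi\rangle\,.
$$
The form of $|p|$ dominates the sum over $I$ of the forms
$$
t_I[f]=\frac1{2\pi}\iint_{I\times I}\frac{|f(y)-f(y')|^2}{|y-y'|^2}\,dy\,dy'\,.
$$
Divide $I$ into $j$ equal pieces. If $f$ has mean zero on each of them, then $t_I[f]\geq j(\pi r)^{-1}\int_I|f|^2$. Thus the $(2j+1)$-st min-max value of $t_I$ is at least $j/(\pi r)$, and $n$ fermions in $I$ have energy at least $n(n-2)/(4\pi r)$. We apply this for each choice of the particles lying in $I$, with the others fixed, and obtain
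$$
\sum_In_I^2\leq2\sum_In_I+4\pi r\sum_j|p_j|\,.
$$
The expectation of the right side is $O((1+r)\langle\Phi,\HD\Phi\rangle)$.
\end{proof}

\section{The Dirac equation in a constant field}\label{app:lz}

We use the Landau--Zener formula \cite{Ze} in the following form. If $f$ is a normalized solution of $ivf'=h(q)f$ with $P_+f\to0$ as $q\to-\infty$, then $|P_+f|^2\to e^{-\pi m^2/v}$ as $q\to+\infty$. The corrections to $P_-$ below are the first terms of the usual superadiabatic expansion \cite{Ne}.

\begin{proof}[Proof of Lemma \ref{lem:lz}]
Let $\Sigma_1=h/\omega$, $\Sigma_2=\sigma_2$ and $\Sigma_3=(m\sigma_3-q\sigma_1)/\omega$. One computes
\begin{gather*}
\Sigma_1'=m\omega^{-2}\Sigma_3\,,\qquad\Sigma_3'=-m\omega^{-2}\Sigma_1\,,\\
i[h,\Sigma_2]=-2\omega\Sigma_3\,,\qquad i[h,\Sigma_3]=2\omega\Sigma_2\,.
\end{gather*}
By the second line, any multiple of $\Sigma_2$ or $\Sigma_3$ is the free time derivative of a symbol which is smaller by a factor $2\omega$. We use this twice and set
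$$
G_0:=\Sigma_1+\alpha_2\Sigma_2+\alpha_3\Sigma_3\,,\qquad\alpha_2:=\frac{vm}{2\omega^3}\,,\qquad\alpha_3:=-\frac{v\alpha_2'}{2\omega}\,.
$$
Then $r:=\mathcal L_vG_0=v\alpha_3'\Sigma_3-vm\omega^{-2}\alpha_3\Sigma_1$, and both $r$ and $\partial_vr$ are $O(\omega^{-6})$.

Let $U(q,q')$ be the unitary propagator of $iv\partial_qU=hU$, and define
$$
G(q):=G_0(q)-\frac1v\int_{-\infty}^qU(q,q')\,r(q')\,U(q,q')^*\,dq'\,.
$$
Then $\mathcal L_vG=0$, so the matrices $G(q)$ are unitarily equivalent. Letting $q\to-\infty$ shows that their eigenvalues are $\pm1$.

For $q\leq2$ we have $G-G_0=O(\omega^{-5})$, and the equation gives $\partial_q(G-G_0)=O(\omega^{-4})$. By Duhamel's formula, $|\partial_vU(q,q')|\lesssim\omega(q')^2$ for $q'\leq q\leq2$, so $\partial_v(G-G_0)=O(\omega^{-3})$. Hence $\Gin:=\frac12(1-G)$ satisfies \eqref{eq:lzbound}.

We define $\Gout$ in the same way, integrating from $+\infty$. The trace in \eqref{eq:lz} is independent of $q$, and its limit as $q\to+\infty$ is given by the Landau--Zener formula.
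\end{proof}

\section{Construction of the Hamiltonian}\label{app:ham}

\begin{proof}[Proof of Proposition \ref{prop:ham}]
\emph{Self-adjointness.} In this step constants may depend on $\epsilon$ and $\kappa$. Let $V=H_\kappa-\HD$. By \eqref{eq:tr3}, the part of $E_\kappa(x)$ which changes $\mathcal N$ is bounded. Thus $V$ is bounded relative to $(\mathcal N+1)^2$. The part of $V$ which changes $\mathcal N$ does so by at most four and is bounded relative to $\mathcal N+1$.

Let $V_n=1_{\mathcal N\leq n}V1_{\mathcal N\leq n}$ and $U_n(t)=e^{-it(\HD+V_n)}$. Uniformly in $n$ we have $\pm i[V_n,(\mathcal N+1)^{2j}]\leq C_j(\mathcal N+1)^{2j}$, and therefore
$$
\|(\mathcal N+1)^jU_n(t)\Phi\|\leq e^{C_j|t|}\|(\mathcal N+1)^j\Phi\|\,.
$$
By Duhamel's formula and interpolation, $U_n(t)$ converges strongly to a unitary group $U(t)$, and on $\bigcap_j\operatorname{dom}\mathcal N^j$ it converges in the graph norm of every $\mathcal N^j$. For $\Phi\in\mathcal D$ the vectors
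$$
\HD U_n(t)\Phi=U_n(t)(\HD+V_n)\Phi-V_nU_n(t)\Phi
$$
converge in these norms too. So $U(t)$ preserves $\mathcal D$, and $i\partial_tU(t)\Phi=H_\kappa U(t)\Phi$ holds in these norms. Being dense and invariant, $\mathcal D$ is a core.

\emph{Proof of \eqref{eq:uv}.} Let $\Phi\in\mathcal D$ be normalized, let $\kappa\geq\kappa_0$, and put $\mathcal G=\langle\Phi,(H_{\kappa_0}+1)\Phi\rangle$. The function $\eta_x:=\kappa\partial_\kappa\theta_x^\kappa$ is bounded and supported in $|y-x|\leq\kappa^{-1}$, and
$$
\kappa\partial_\kappa H_\kappa=\int g(\epsilon x)\,Q(\eta_x)E_\kappa(x)\,dx\,.
$$
Write $Q(\eta_x)=Q^0(\eta_x)+J+J^*$ with $J=Q(\beta)$ and $\beta=P_-\eta_xP_+$. We commute $J$ to the right and subtract the vacuum expectation. With $E=E_\kappa(x)$ this gives
\begin{equation}\label{eq:dkappa}
\begin{split}
\kappa\partial_\kappa\langle\Phi,\tilde H_\kappa\Phi\rangle=\int g(\epsilon x)\Big(&\langle Q^0(\eta_x)\Phi,E\Phi\rangle+2\re\langle J\Phi,E\Phi\rangle\\
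&+\epsilon^2\langle\Phi,Q([\beta,\theta_x^\kappa])\Phi\rangle\Big)dx\,.
\end{split}
\end{equation}

We have $\|\beta\|_2\lesssim1$ by \eqref{eq:tr1}, and $\|\eta_x1_{|p|\leq\sqrt\kappa}\|_2^2\lesssim\kappa^{-1/2}$. Splitting the momenta at $\sqrt\kappa$, we conclude that
$$
\|\beta\omega^{-1/2}\|_2+\|\omega^{-1/2}\beta\|_2\lesssim\kappa^{-1/4}\,.
$$
Expand $J=\sum_j\psi^*(\beta\omega^{-1/2}f_j)\,\psi(\omega^{1/2}f_j)$ in an orthonormal basis $f_j\in\operatorname{dom}\omega$ of the range of $P_+$. The Schwarz inequality gives $\|J\Phi\|\lesssim\kappa^{-1/4}\mathcal G^{1/2}$. Together with Lemma \ref{lem:pauli},
$$
\int g(\epsilon x)\big(\|Q^0(\eta_x)\Phi\|^2+\|J\Phi\|^2\big)dx\lesssim\epsilon^{-1}\kappa^{-1/2}\mathcal G\,.
$$
Applying \eqref{eq:tr2} and Lemma \ref{lem:pauli} to $E_\kappa-E_{\kappa_0}$, we also find
$$
\int g(\epsilon x)\,\|E_\kappa(x)\Phi\|^2\,dx\lesssim\epsilon^2(1+\log\kappa)^2\,\mathcal G\,.
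$$

For the last term in \eqref{eq:dkappa}, let $P_-+\varrho$ be the one-particle density matrix of $\Phi$. As observed in \cite{BBHS}, the inequality $0\leq P_-+\varrho\leq1$ means that $\varrho^2\leq P_+\varrho P_+-P_-\varrho P_-$. Hence $\|\omega^{1/2}\varrho\|_2^2\leq\langle\Phi,\HD\Phi\rangle$, and
$$
|\langle\Phi,Q([\beta,\theta_x^\kappa])\Phi\rangle|=|\Tr([\beta,\theta_x^\kappa]\varrho)|\lesssim\kappa^{-1/4}\mathcal G^{1/2}\,.
$$
Altogether, \eqref{eq:dkappa} is $O(\kappa^{-1/5}\mathcal G)$, and integration in $\kappa$ proves \eqref{eq:uv}.

For large $\kappa_0$, the forms $\tilde H_\kappa-\tilde H_{\kappa_0}$ thus have relative bound less than $1/2$ and converge in the relative form norm. By the KLMN theorem the limiting form defines a self-adjoint operator $\tilde H_\infty$, which is the norm resolvent limit of $\tilde H_\kappa$.
\end{proof}

\end{document}
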